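# The Faraday threshold and the existence of Faraday waves for the free-boundary Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** A layer of viscous fluid with surface tension rests on a plate that oscillates vertically with amplitude $A$ and frequency $\omega$. We prove that, for every viscosity and every nonconstant oscillation profile, the flat surface loses nonlinear stability at an amplitude comparable to $\omega^{-2}+\omega^{-1/2}$, uniformly in $\omega>0$. For sinusoidal forcing, and for a class of time-symmetric forcings, the flat surface is nonlinearly unstable at every amplitude above a constant multiple of this threshold. For sinusoidal forcing we also prove that Faraday waves exist: time-periodic standing waves of the full free-boundary problem bifurcate from the flat state for all values of the physical parameters. For almost all values we obtain subharmonic rolls and squares.

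## 1. Introduction

A fluid of unit density, viscosity $\mu>0$, surface tension $\sigma>0$ and mean depth $b>0$ lies on a plate at height $Af(\omega t)-b$, under gravity $g>0$. The profile $f$ is smooth, nonconstant and $1$-periodic. The horizontal cross-section is $\Sigma=(\mathbb R/L_1\mathbb Z)\times(\mathbb R/L_2\mathbb Z)$. Put
$$a=A\omega^2,\qquad \phi=f'',\qquad T=1/\omega .$$
In the frame of the plate the fluid occupies $\{-b<x_3<\eta(x',t)\}$, with $\int_\Sigma\eta=0$, and
$$
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla p=\mu\Delta u,\quad \operatorname{div}u=0&\text{in the fluid},\\
\partial_t\eta=u\cdot\mathcal N,\quad (pI-\mu\mathbb Du)\mathcal N=\big((g+a\phi(\omega t))\eta-\sigma\mathfrak H(\eta)\big)\mathcal N&\text{at }x_3=\eta,\\
u=0&\text{at }x_3=-b.
\end{cases}\tag{1.1}
$$
Here $\mathcal N=(-\nabla\eta,1)$, $\mathbb Du=\nabla u+\nabla u^{\top}$ and $\mathfrak H(\eta)=\operatorname{div}(\nabla\eta/|\mathcal N|)$. The *flat state* is the zero solution.

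### Previous results

Faraday [10] observed that strong enough shaking replaces the flat state by standing waves of period $2T$. Benjamin and Ursell [4] reduced the linearized inviscid problem to Mathieu's equation. The linearized viscous problem has memory [5] and admits no such reduction. It has been studied by numerical Floquet analysis and continued fractions [13, 14, 21], and by formal expansions for small [18] and large [7] viscosity. The theory of the wave patterns rests on formal weakly nonlinear expansions [8, 19].

The best rigorous nonlinear result I know is due to Altizio, Tice, Wu and Yasuda [1]: the flat state is exponentially stable if $A\omega^2+A\omega^3$ is small. They also treat $\sigma=0$ under a stronger condition. They mark the rest of the $(\omega,A)$-plane as unknown.

I know of no earlier proof of nonlinear instability for (1.1), or of the existence of a nontrivial time-periodic solution. Known constructions of viscous free-surface waves, such as [9, 15, 22], use a force that directly displaces the equilibrium, or flow down an incline.

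### Results

Section 2 gives a local solution theory for the state $z$ (surface and velocity) in a Hilbert space $X$. It covers the small $H^3\times H^2$ data of [1, Theorem 2.3]. For given $(A,\omega)$, call the flat state

* *stable* if there are $\lambda,C'>0$ such that all sufficiently small data give global solutions with $\|z(t)\|_X\le C'e^{-\lambda t}\|z(0)\|_X$;
* *unstable* if there is $\delta_0>0$ such that some solutions with arbitrarily small $\|z(0)\|_X$ reach $\|\eta(t)\|_{L^2}\ge\delta_0$.

Unless stated otherwise, $c,C>0$ depend only on $\mu,g,\sigma,b,L_1,L_2,f$.

**Theorem 1 (the stability diagram).** *The following hold for all $\omega>0$.*

**(a)** *If $A\omega^2\le c(1+\omega^{3/2})$, the flat state is stable.*

**(b)** *For each $\varepsilon>0$ there is $C_\varepsilon$ with the following property. If $A_0\omega^2\ge C_\varepsilon(1+\omega^{3/2})$, the flat state is unstable for all $A\in[A_0,2A_0]$ outside a set of measure at most $\varepsilon A_0$.*

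**(c)** *Suppose $f$ is even about a point where $f''<0$, as is $f(t)=\cos(2\pi t-\delta)$. Then the flat state is unstable for every $A$ with $A\omega^2\ge C(1+\omega^{3/2})$, and the linear growth rate is at least $c(A\omega^2)^{2/3}$.*

Let $A_c(\omega)$ be the infimum of the amplitudes at which the flat state is not stable. For every profile, (a) and (b) give
$$c\,(\omega^{-2}+\omega^{-1/2})\le A_c(\omega)\le C\,(\omega^{-2}+\omega^{-1/2}).$$
At high frequency, [1] gives $A_c\ge c\,\omega^{-3}$ and no upper bound. The true order $\omega^{-1/2}$ is that of the Stokes layer thickness, as dimensional analysis suggests.

**Theorem 2 (Faraday waves).** *Let $f(t)=\cos(2\pi t-\delta)$, and fix any $\mu,b,\omega,L_1,L_2>0$.*

**(a)** *Let $g,\sigma>0$, and let $k$ be a positive multiple of $2\pi/L_1$. There is a real-analytic curve $(A_\varepsilon,u_\varepsilon,p_\varepsilon,\eta_\varepsilon)$, $0\le\varepsilon<\varepsilon_0$, of $2T$-periodic strong solutions of (1.1), issuing from the flat state at a positive amplitude. The surface $\eta_\varepsilon$ is independent of $x_2$, and is even and $2\pi/k$-periodic in $x_1$. For $\varepsilon>0$ it is nonconstant in both $x_1$ and $t$.*

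**(b)** *For almost every $(g,\sigma)$ the curve can be chosen subharmonic: for some $n\ge1$,*
$$\eta_\varepsilon=\varepsilon^n\zeta(t)\cos kx_1+O(\varepsilon^{n+1}),\qquad \zeta(t+T)=-\zeta(t),\quad\zeta\not\equiv0 .$$
*There are also such curves with $\cos kx_1$ replaced by $\cos\xi_1x_1\cos\xi_2x_2$, whenever $\xi_i$ is a positive multiple of $2\pi/L_i$ and $1/3<\xi_1^2/\xi_2^2<3$.*

Several limitations should be noted. We assume $\sigma>0$. The size of the admissible data in Theorem 1(a) may depend on $(A,\omega)$. We do not know whether Theorem 1(c) needs its symmetry hypothesis. We do not prove that the waves are stable, or that they bifurcate exactly at $A_c$.

### The main difficulty

When effective gravity points upward, perturbations grow as in the Rayleigh–Taylor instability [7]. But this growth can be undone later in the period. For this reason Mathieu's equation has stable windows at arbitrarily large amplitude.

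To prove Theorem 1(c), we show that the vorticity of a deep viscous layer prevents such cancellation (Lemma 6.1). We also find a Lorentzian form for which the monodromy operator is self-adjoint, and this supplies a Floquet solution that starts to grow. Indefinite metrics are classical for the unforced problem [2]. The point here is that one form works for all values of gravity at once.

Theorem 1(b) uses subharmonicity in the complexified amplitude, in the spirit of Herman [11]. Theorem 2 comes from a sign change of a Hill determinant, caused by the boundary layer at the plate.

## 2. The nonlinear period map

Let $\Omega=\Sigma\times(-b,0)$, with top boundary identified with $\Sigma$, and let $\tilde\eta$ be the decaying harmonic extension of $\eta$. As in [1], pull $u,p$ back to $\Omega$ by $\Phi=(x',x_3+(1+x_3/b)\tilde\eta)$. With $J=\det\nabla\Phi$ and $\mathcal A=(\nabla\Phi)^{-\top}$, this replaces
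$$\partial_i\ \text{ by }\ \mathcal A_{ij}\partial_j,\qquad \partial_t\ \text{ by }\ \partial_t-J^{-1}(1+x_3/b)\,\partial_t\tilde\eta\,\partial_3 .$$
Following Beale [3], set $v=J\mathcal A^\top u$. The constraints become linear:
$$\operatorname{div}v=0,\qquad v|_{x_3=-b}=0,\qquad \partial_t\eta=v_3|_\Sigma,\qquad \textstyle\int_\Sigma\eta=0. \tag{2.1}$$
For $U=(v,p,\eta)$ define $\mathcal L_aU=(F,G_1,G_2,G_3)$ by
$$
\begin{aligned}
F&=\partial_tv-\mu\Delta v+\nabla p,\qquad G_i=(\partial_3v_i+\partial_iv_3)|_\Sigma\quad(i=1,2),\\
G_3&=(p-2\mu\partial_3v_3)|_\Sigma-(g+a\phi(\omega t))\eta+\sigma\Delta\eta .
\end{aligned}
$$
Dot the stress condition with the tangents $e_i+\partial_i\eta\,e_3$ and with $\mathcal N/|\mathcal N|^2$. Then (1.1) becomes $\mathcal L_aU=\mathcal Q(U)$, where $\mathcal Q$ is at least quadratic and does not depend on $a$.

Let $P=(1-\partial_1^2-\partial_2^2)^{1/2}$ and $\mathcal H^j=\{v:Pv\in H^j(\Omega)\}$. On the time interval $(0,T)$ put
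$$\mathbb E=H^1_t\mathcal H^0\cap L^2_t\mathcal H^2,\quad \mathbb Y=H^1_tH^{5/2}(\Sigma)\cap L^2_tH^{7/2}(\Sigma),\quad \mathbb G=H^{1/4}_tH^1(\Sigma)\cap L^2_tH^{3/2}(\Sigma).$$
Let $\mathbb U$ be the space of $U\in\mathbb E^3\times L^2_t\mathcal H^1\times\mathbb Y$ satisfying (2.1), and let $\mathbb F=(L^2_t\mathcal H^0)^3\times\mathbb G^2\times L^2_tH^{3/2}(\Sigma)$. For $U\in\mathbb U$, the state $z=(\eta,v)$ is continuous in time with values in
$$X=\{(\eta,v)\in H^3(\Sigma)\times(\mathcal H^1)^3:\ \textstyle\int\eta=0,\ \operatorname{div}v=0,\ v|_{x_3=-b}=0\}.$$
A strong solution is one that lies in $\mathbb U$ on each period.

**Lemma 2.1.** *Near $0$, the map $\mathcal Q:\mathbb U\to\mathbb F$ is real-analytic and $\mathcal Q(U)=O(\|U\|^2)$.*

*Proof.* We have $\mathcal H^1\subset L^\infty_{x_3}H^{3/2}(\Sigma)$, and $H^{3/2}(\Sigma)$ is an algebra that multiplies $H^1(\Sigma)$. Hence $\mathcal H^1\cdot\mathcal H^0\subset\mathcal H^0$. Since $\mathbb E\subset L^\infty_t\mathcal H^1$, the Leibniz rule shows that $\mathcal H^1$ and $\mathbb E$ are Banach algebras. Also $\tilde\eta,\nabla\tilde\eta\in\mathbb E$ and $\partial_t\tilde\eta\in L^2_t\mathcal H^1$. So $J^{\pm1}$, $\mathcal A$ and $u$ are analytic functions of $U$ with values in $\mathbb E$, and $u-v=O(\|U\|^2)$.

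Each interior term is now a product of type $L^\infty_t\mathcal H^1\cdot L^2_t\mathcal H^0$ or $L^2_t\mathcal H^1\cdot L^\infty_t\mathcal H^0$. On the boundary, the parabolic trace theorem [16, Chapter 4] sends gradients of elements of $\mathbb E$ into $\mathbb G$, and $\nabla^2\eta\in L^2_tH^{3/2}$. The coefficients are analytic functions of $\tilde\eta|_\Sigma$ and $\nabla\tilde\eta|_\Sigma$. These lie in the algebra $H^1_tH^{3/2}$, which multiplies $L^2_tH^{3/2}$ and, by interpolation, $\mathbb G$. ∎

**Lemma 2.2.** *The map $U\mapsto(\mathcal L_aU,z(0))$ is an isomorphism $\mathbb U\to\mathbb F\times X$. The monodromy operator $M(a):z(0)\mapsto z(T)$ of $\mathcal L_aU=0$ is compact on $X$.*

*Proof.* We first remove the boundary data. Extend $G'=(G_1,G_2)$ to $t\in\mathbb R$, and take Fourier transforms in $(t,x')$. Let $R=(1+|\tau|+|\xi|^2)^{1/2}$, and let $\chi$ be a cutoff equal to $1$ near $x_3=0$ and to $0$ near $-b$. Put $\hat\psi=\frac12x_3^2\chi(x_3)e^{Rx_3}\hat G'$. The field $(\partial_3\psi,-\operatorname{div}'\psi)$ is divergence-free, vanishes on both boundaries, and has tangential data $G'$. It lies in $\mathbb E^3$, because $\|\partial_3^j\hat\psi\|_{L^2(-b,0)}\le CR^{j-5/2}|\hat G'|$. Subtract it from $v$, and subtract an extension of the remaining normal datum from $p$. We may thus assume $G_i=0$.

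On each horizontal Fourier mode the problem is a bounded perturbation of a self-adjoint parabolic equation with compact resolvent; see (3.2). So it has a unique strong solution and compact monodromy. It remains to prove estimates that are uniform in the mode. Their constants may depend on $a,\omega$. Since $P$ commutes with the equations, we may work with one horizontal derivative fewer. Thus let $F\in L^2_tL^2$, $v(0)\in H^1$ and $\eta(0)\in H^2$.

Testing with $P^2v$ gives
$$\tfrac12\tfrac d{dt}\big(\|Pv\|^2+\sigma\|\nabla P\eta\|^2\big)+\tfrac\mu2\|\mathbb DPv\|^2=(F,P^2v)-(g+a\phi)(P\eta,Pv_3)_\Sigma .$$
Korn's and Gronwall's inequalities bound $\eta$ in $L^\infty_tH^2$ and $Pv$ in $L^2_tH^1$. Hence they bound $v|_\Sigma$ and $\partial_t\eta$ in $L^2_tH^{3/2}$. So $\Pi=(g+a\phi)\eta-\sigma\Delta\eta$ is bounded in $L^\infty_tL^2$, and $\partial_t\Pi$ in $L^2_tH^{-1/2}$. Testing with $\partial_tv$ gives
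$$\|\partial_tv\|^2+\tfrac d{dt}\big(\tfrac\mu4\|\mathbb Dv\|^2+(\Pi,v_3)_\Sigma\big)=(F,\partial_tv)+(\partial_t\Pi,v_3)_\Sigma ,$$
which bounds $\partial_tv$ in $L^2_tL^2$. Stationary Stokes regularity with Dirichlet data now bounds $v$ in $L^2_tH^2$ and $\nabla p$ in $L^2_tL^2$. The normal stress condition gives $\int_\Sigma p=0$, and then bounds $\eta$ in $L^2_tH^{5/2}$. This proves the isomorphism.

For homogeneous solutions it follows that $\int_0^T\|P^{1/2}z\|_X^2\,dt\le C\|z(0)\|_X^2$. Restarting at time $t$ gives $\|P^{1/2}z(T)\|_X\le C\|P^{1/2}z(t)\|_X$. Hence $P^{1/2}M$ is bounded, and $M$ is the norm limit of its compact restrictions to finitely many modes. ∎

By the implicit function theorem, each small $z(0)\in X$ gives a unique small solution $U\in\mathbb U$ of (1.1). The period map $\mathcal P:z(0)\mapsto z(T)$ is analytic, with $\mathcal P'(0)=M$. Write $\operatorname{spr}$ for spectral radius.

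**Proposition 2.3.** *The flat state is stable if $\operatorname{spr}M<1$, and unstable if $\operatorname{spr}M>1$.*

*Proof.* In the first case $\mathcal P$ is a contraction near $0$ in an equivalent norm.

In the second case choose $\varrho\in(1,\operatorname{spr}M)$ such that $M$ has no spectrum of modulus $\varrho$. On sequences $(z_n)_{n\le0}$ with norm $\sup\varrho^{-n}\|z_n\|_X$, consider the map $(z_n)\mapsto(z_{n+1}-\mathcal P(z_n))_{n<0}$. It is $C^1$ near $0$. By the spectral splitting at modulus $\varrho$, its derivative at $0$ is onto and has a nontrivial finite-dimensional kernel. So the map has small nonzero zeros.

Such a zero gives a nonzero solution on $(-\infty,0]$ that tends to $0$ as $t\to-\infty$. Its surface is not identically flat. Otherwise $\|u\|_{L^2}$ would be nonincreasing, hence zero. Translating this solution by multiples of $T$ proves instability. ∎

## 3. A single wavenumber

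### The reduced system

Consider $\mathcal L_aU=0$ on the mode $e^{i\xi\cdot x'}$, and let $k=|\xi|$. The mode $\xi=0$, and the horizontal velocity perpendicular to $\xi$, solve heat equations with a Dirichlet condition below and a Neumann condition above. They decay exponentially. The rest of the velocity is determined by $v_3$ through incompressibility.

Put $y=kx_3\in(-d,0)$, where $d=kb$. Define
$$H=\{w\in H^1(-d,0):w(-d)=0\},\qquad \|w\|^2=\langle w,w\rangle=\int|w|^2+|w'|^2,$$
$$V=\{w\in H^2(-d,0):w(-d)=w'(-d)=0\},\qquad \mathfrak b(w,w)=\int4|w'|^2+|w''+w|^2 .$$
Then $\int|v|^2dx_3=k^{-1}\|v_3\|^2$ and $\frac\mu2\int|\mathbb Dv|^2dx_3=\mu k\,\mathfrak b(v_3,v_3)$.

Write $|\cdot|_2$ for the $L^2$ norm. Integration by parts gives
$$\mathfrak b(w,w)=|w''|_2^2+2|w'|_2^2+|w|_2^2+2\operatorname{Re}w(0)\overline{w'(0)} .$$
Also $2|w(0)w'(0)|\le4|w'|_2(|w|_2|w''|_2)^{1/2}\le4|w'|_2^2+\frac12(|w|_2^2+|w''|_2^2)$. Averaging the resulting bound with $\mathfrak b(w,w)\ge4|w'|_2^2$ gives $\mathfrak b(w,w)\ge\frac14\|w\|_{H^2}^2$. So $\mathfrak b$ defines a self-adjoint operator $B\ge\frac14$ on $H$ with compact resolvent. The vector $\mathbf e=\sinh(y+d)/\cosh d$ satisfies $\langle w,\mathbf e\rangle=w(0)$ and $\|\mathbf e\|^2=\tanh d$.

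Write $v_3=\mu k^2w$, rescale time so that the period is $1$, and set
$$h=\frac{\omega}{\mu k^2},\qquad \gamma=\frac{g+\sigma k^2}{\mu^2k^3},\qquad \Gamma=\frac a{\mu^2k^3},\qquad q(t)=\gamma+\Gamma\phi(t). \tag{3.1}$$
The weak form of the linearized equations becomes
$$h\dot\eta=\langle w,\mathbf e\rangle,\qquad h\dot w=-Bw-q\eta\,\mathbf e. \tag{3.2}$$
For this system we write $z=(\eta,w)$ and $\|z\|^2=|\eta|^2+\|w\|^2$. Its monodromy $M_k$ maps $\mathbb C\times H$ boundedly into $\mathbb C\times V$ and is an entire function of $\Gamma$. Translating $f$ in time does not change its nonzero eigenvalues.

We have $\operatorname{spr}M\ge\operatorname{spr}M_k$. Since $M$ is compact, $\operatorname{spr}M<1$ if $\operatorname{spr}M_k<1$ for every $k$. Lattice wavenumbers are bounded below, so throughout we assume $d\ge c$ and $0<\gamma\le C$.

### The dispersion function

Let
$$m(s)=\langle(s+B)^{-1}\mathbf e,\mathbf e\rangle,\qquad D(s)=\frac s{m(s)},\qquad Z(\tau)=\gamma+D(i\tau),\qquad\beta=\frac1{m(0)} .$$
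Since $\beta=\min\{\mathfrak b(w,w):w\in V,\ w(0)=1\}$, we have $\frac14\le\beta\le C$.

**Lemma 3.1.** *There are $\kappa_j\ge\frac14$ and $c_j\ge0$, with $\sum c_j\le4\beta$, such that for $s\notin(-\infty,-\frac14]$,*
$$D(s)=\beta s+s^2\coth d+\sum_jc_j\frac{\kappa_js^2}{s+\kappa_j}. \tag{3.3}$$
*For real $\tau$,*
$$|\operatorname{Im}Z(\tau)|\ge\tfrac14|\tau|,\qquad |Z(\tau)|\ge c(\gamma+|\tau|+\tau^2),\qquad|Z'(\tau)|\le C(1+|\tau|). \tag{3.4}$$
*As $d\to\infty$, $D$ converges locally uniformly off $(-\infty,-\frac14]$ to*
$$D_\infty(s)=(s+2)^2-4\sqrt{1+s}.$$
*For fixed $d$, $\operatorname{Im}D(i\tau)\sim\tau^{3/2}/(\sqrt2\sinh^2d)$ as $\tau\to+\infty$.*

*Proof.* Let $(\kappa_j,\psi_j)$ be the orthonormal eigenpairs of $\mathfrak b$ restricted to $\mathbf e^\perp$. Put $w_0=\beta B^{-1}\mathbf e$ and $c_j=|\langle w_0,\psi_j\rangle|^2$. Since $\langle w_0,\mathbf e\rangle=1$, we have $\coth d+\sum c_j=\|w_0\|^2\le4\beta$.

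For $s>0$ let $w=(s+B)^{-1}\mathbf e/m(s)$, so that $w-w_0\perp\mathbf e$. Testing its equation with $\psi_j$ and with $w_0$ gives
$$\langle w-w_0,\psi_j\rangle=-\frac{s\langle w_0,\psi_j\rangle}{s+\kappa_j},\qquad \frac1{m(s)}=\beta+s\langle w,w_0\rangle .$$
Together with analytic continuation, these give (3.3).

From (3.3) we read off $\operatorname{Im}D(i\tau)/\tau\ge\beta$, $\operatorname{Re}D(i\tau)\le-\tau^2$, $|D(i\tau)|\le C(|\tau|+\tau^2)$, and the bound on $Z'$. For large $|\tau|$ we have $|Z|\ge\tau^2/2\ge\gamma$. For bounded $|\tau|$ we have $\gamma+\tau^2\le|Z|+C|\tau|\le C|Z|$. This proves (3.4).

Finally, put $r=\sqrt{1+s}$. The function $w=(s+B)^{-1}\mathbf e$ solves $(\partial_y^2-1)(\partial_y^2-r^2)w=0$, with $w''+w=0$ and $(s+3)w'-w'''=1$ at $y=0$. It is a combination of $\cosh r(y+d)-\cosh(y+d)$ and $\sinh r(y+d)-r\sinh(y+d)$. Solving for the two coefficients gives the classical formula (compare [13])
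$$D(s)=\frac{r(r^4+2r^2+5)\cosh d\cosh rd-(r^4+6r^2+1)\sinh d\sinh rd-4r(r^2+1)}{r\sinh d\cosh rd-\cosh d\sinh rd}.$$
This gives the limit $D_\infty$ away from $s=0$, and near $s=0$ by the maximum principle. It also gives $D=r^4\coth d+r^3/\sinh^2d+O(|r|^2)$ as $s\to i\infty$. ∎

### A Lorentzian form

For $\operatorname{Re}s\ge0$ put $\ell_s(z)=\eta+\langle(s+B)^{-1}w,\mathbf e\rangle$, and define
$$[z,\tilde z]=\beta\,\ell_0(z)\overline{\ell_0(\tilde z)}-\langle B^{-1}w,\tilde w\rangle .$$
This Hermitian form has one positive square, satisfies $|[z,z]|\le C\|z\|^2$, and does not involve $q$.

Write (3.2) as $h\dot z=\mathcal G_qz$. Then $\ell_0(\mathcal G_qz)=-q\eta/\beta$, and substitution gives
$$[\mathcal G_qz,\tilde z]=\langle w,\tilde w\rangle-q\,\eta\,\overline{\tilde\eta}. \tag{3.5}$$
In particular, solutions satisfy
$$\tfrac h2\tfrac d{dt}[z,z]=\|w\|^2-(\operatorname{Re}q)|\eta|^2. \tag{3.6}$$

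For $\lambda>0$ we have
$$\frac1{D(\lambda)}+\langle B^{-1}(\lambda+B)^{-1}\mathbf e,\mathbf e\rangle=\frac{m(\lambda)}\lambda+\frac{m(0)-m(\lambda)}\lambda=\frac1{\beta\lambda}.$$
Cauchy–Schwarz therefore gives $\beta\lambda|\ell_0(z)|^2\le D(\lambda)|\eta|^2+\langle(1+\lambda B^{-1})w,w\rangle$. Equivalently,
$$\lambda[z,z]\le\|w\|^2+D(\lambda)|\eta|^2. \tag{3.7}$$

## 4. Stability: proof of Theorem 1(a)

Fix a small $\varepsilon>0$. By (3.1), if $a\le c(1+\omega^{3/2})$ with $c$ small, then every wavenumber satisfies
$$\Gamma\le\varepsilon\max(\gamma,h^{3/2}). \tag{4.1}$$
We show that, for $\Gamma\geq0$, (4.1) excludes eigenvalues of $M_k$ on the unit circle. This suffices. Indeed, at $\Gamma=0$ the energy $\gamma|\eta|^2+\|w\|^2$ is nonincreasing, so $\operatorname{spr}M_k\le1$ there, and the spectral radius of a compact operator varies continuously.

Suppose $e^{i\theta}$ is an eigenvalue, with $|\theta|\le\pi$. Expand the corresponding solution as $\eta=\sum\eta_ne^{i(\theta+2\pi n)t}$, and let $\phi_n$ be the Fourier coefficients of $\phi$. Note that $\phi_0=0$. Eliminating $w$ from (3.2), we find that $(\eta_n)\in\ell^1$ is nonzero and
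$$Z(\tau_n)\eta_n+\Gamma\sum_j\phi_{n-j}\eta_j=0,\qquad\tau_n=h(\theta+2\pi n). \tag{4.2}$$
If $\Gamma\le\varepsilon\gamma$, this contradicts $|Z|\ge c\gamma$. So assume $\Gamma\le\varepsilon h^{3/2}$.

*Step 1: $\theta=0$.* For $n\ne0$ we have $|\tau_n|\ge\pi h$. Hence (3.4) gives
$$|Z(\tau_n)|\ge c(h+h^2)\ge ch^{3/2},\qquad|\partial_\theta Z(\tau_n)|\le C|Z(\tau_n)|.$$
Restrict the matrix in (4.2) to $\ell^1(\mathbb Z\setminus\{0\})$. By a Neumann series it has an inverse $\mathsf R_\theta$, and
$$\|\mathsf R_\theta\|+\|\partial_\theta\mathsf R_\theta\|\le\frac C{h+h^2}\qquad(|\theta|\le\pi).$$
So we may normalize $\eta_0=1$. Then $(\eta_n)_{n\ne0}=-\Gamma\mathsf R_\theta\hat\phi$, where $\hat\phi=(\phi_n)_{n\neq0}$, and $\sum_{n\ne0}|\eta_n|\le C\varepsilon<1$. The equation for $n=0$ reads
$$Z(h\theta)=\Gamma^2\mathsf S(\theta),\qquad\mathsf S(\theta)=\sum_{n\ne0}\phi_{-n}(\mathsf R_\theta\hat\phi)_n .$$
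The involution $(\eta_n)\mapsto(\overline{\eta_{-n}})$ commutes with $\mathsf R_0$ and fixes $\hat\phi$, so $\mathsf S(0)$ is real. Taking imaginary parts,
$$\tfrac14h|\theta|\le\Gamma^2|\mathsf S(\theta)-\mathsf S(0)|\le C\Gamma^2h^{-2}|\theta|\le C\varepsilon^2h|\theta| .$$
Thus $\theta=0$.

*Step 2.* Now $\eta$ is real, periodic and strictly positive. By (4.2) and (3.4), $\sum n^2|\eta_n|<\infty$. So $\eta\in C^2$ and $D(h\partial_t)\eta+q\eta=0$, and the series (3.3) applied to $\eta$ converges uniformly. The multiplier $\kappa s^2/(s+\kappa)$, with $s=h\partial_t$, sends $\eta$ to
$$\kappa h\dot\eta(t)+\kappa^3\int_0^\infty e^{-\kappa y}\big(\eta(t-hy)-\eta(t)\big)\,dy .$$
Over one period, $\int\dot\eta/\eta=0$ and $\int\ddot\eta/\eta=\int(\dot\eta/\eta)^2\ge0$. Jensen's inequality gives $\int\eta(t-hy)/\eta(t)\,dt\ge1$. Therefore
$$0=\int_0^1\frac{D(h\partial_t)\eta}{\eta}\,dt+\int_0^1q\,dt\ge\gamma>0,$$
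a contradiction. Hence $\operatorname{spr}M<1$, and Proposition 2.3 applies. ∎

## 5. Instability for arbitrary profiles: proof of Theorem 1(b)

Both instability proofs use the following choice.

**Choice of wavenumber.** Given $Y>0$ and a large $a$, let $k$ be the largest multiple of $2\pi/L_1$ with $\mu^2k^3\le a/Y$. Then $\Gamma\in[Y,8Y]$. For fixed $Y$,
$$h\to0,\quad\gamma\to0,\quad d\to\infty\qquad\text{as}\qquad a/(1+\omega^{3/2})\to\infty. \tag{5.1}$$

Now fix $h,\gamma,d$ and let $\Gamma$ vary in $\mathbb C$. Put
$$\Lambda(\Gamma)=h\log^+\operatorname{spr}M_k(\Gamma),\qquad\Lambda_0(\Gamma)=\int_0^1\operatorname{Re}\sqrt{-\Gamma\phi(t)}\,dt,$$
with the principal square root. By Vesentini's theorem [20], the logarithm of the spectral radius of a holomorphic operator family is subharmonic. So $\Lambda$ is subharmonic.

**Lemma 5.1.** *We have $\Lambda(\Gamma)\le C(1+|\Gamma|)^{1/2}$ on $\mathbb C$, and $\Lambda(\Gamma)\le\Lambda_0(\Gamma)+\frac12+Ch|\Gamma|$ on $\mathbb R$.*

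*Proof.* Let $\nu(t)>0$ be periodic and $C^1$. Differentiating $\nu^2|\eta|^2+\|w\|^2$ along (3.2) gives
$$\Lambda\le\int_0^1\Big(h\frac{|\dot\nu|}\nu+\frac{|\nu^2-q|}{2\nu}\Big)dt .$$
For the first bound take $\nu^2=1+\sup|q|$. For the second take $\nu=(1+q^2)^{1/4}$. The integrand is then at most $h|\dot q|+\frac12+\sqrt{q_-}$, and $q_-\le(\Gamma\phi)_-$. ∎

**Lemma 5.2.** *There is an absolute constant $C_0$ with the following property. For each $Y>0$, if $h,\gamma,1/d$ are small enough, then $\Lambda(iY)\ge\Lambda_0(iY)-C_0$.*

*Proof.* We first construct a root of $D_\infty$. On $\{\operatorname{Re}s\ge0\}$ we have $\operatorname{Re}D_\infty'\ge2$, and Lemma 3.1 gives $\operatorname{Re}D_\infty(i\tau)\le0$. So each horizontal half-line in this half-plane contains exactly one point where $\operatorname{Re}D_\infty=0$. These points form a smooth curve. Since $|D_\infty'|\ge2$, $D_\infty$ maps this curve diffeomorphically onto $i\mathbb R$.

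Hence there is a smooth periodic $\lambda(t)$ with $\operatorname{Re}\lambda\ge0$ and $D_\infty(\lambda)=-iY\phi$. With $\lambda_0=\sqrt{-iY\phi}$, this equation reads
$$(\lambda+2-\lambda_0)(\lambda+2+\lambda_0)=4\sqrt{1+\lambda}.$$
The angle between $\lambda+2$ and $\lambda_0$ is at most $3\pi/4$, so $|\lambda+2+\lambda_0|\ge|\lambda+2|/\sqrt2$. Thus $|\lambda-\lambda_0|$ is bounded by an absolute constant.

Solve (3.2) with $q=\gamma+iY\phi$ and $z(0)=(1,0)$. We have $\beta|\eta|^2\le2[z,z]+C\|w\|^2$. So for small $\gamma$, (3.6) gives $h\frac d{dt}[z,z]\ge-(4\gamma/\beta)[z,z]$. Hence $[z,z]>0$ for all $t\ge0$, which means
$$\|B^{-1/2}w\|<\sqrt\beta\,|\ell_0(z)| .$$
Since $B\ge\frac14$ and $\operatorname{Re}\lambda\ge0$, we have $\|\lambda(\lambda+B)^{-1}\|\le\vartheta$ for some $\vartheta=\vartheta(Y)<1$. Using $\|B^{-1/2}\mathbf e\|^2=1/\beta$, we get
$$|\ell_0(z)-\ell_\lambda(z)|=|\langle\lambda(\lambda+B)^{-1}B^{-1/2}w,B^{-1/2}\mathbf e\rangle|\le\vartheta|\ell_0(z)| .$$
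Therefore $|\eta|+\|B^{-1/2}w\|\le C_Y|\ell_\lambda(z)|$.

Differentiation gives
$$h\tfrac d{dt}\ell_\lambda(z)=\lambda\ell_\lambda(z)-m(\lambda)\big(D(\lambda)-D_\infty(\lambda)+\gamma\big)\eta-h\dot\lambda\langle(\lambda+B)^{-2}w,\mathbf e\rangle .$$
If $h,\gamma,1/d$ are small, the last two terms together have modulus at most $|\ell_\lambda(z)|$. So $h\frac d{dt}\log|\ell_\lambda(z)|\ge\operatorname{Re}\lambda-1$. Integrating over $n$ periods and letting $n\to\infty$ gives $\Lambda(iY)\ge\int_0^1\operatorname{Re}\lambda\,dt-1$. ∎

*Proof of Theorem 1(b).* Let $d\varpi=Y\,d\Gamma/(\pi(Y^2+\Gamma^2))$ be harmonic measure on $\mathbb R$ seen from $iY$. The function $\Lambda_0$ is harmonic in the upper half-plane, and $\Lambda,\Lambda_0=O(|\Gamma|^{1/2})$ at infinity. The Phragmén–Lindelöf principle gives
$$\Lambda(iY)\le\int\Lambda\,d\varpi,\qquad\Lambda_0(iY)=\int\Lambda_0\,d\varpi .$$
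Let $\mathcal E=\{\Gamma\in[Y,16Y]:\Lambda(\Gamma)=0\}$. The two lemmas yield
$$\int_{\mathcal E}\Lambda_0\,d\varpi\le C_0+\tfrac12+C\int\min\big(h|\Gamma|,(1+|\Gamma|)^{1/2}\big)\,d\varpi .$$
The last integral tends to $0$ with $h$. Since $\phi$ is nonzero with mean zero, it is negative somewhere. So the left side is at least $c|\mathcal E|/\sqrt Y$. Hence $|\mathcal E|\le C\sqrt Y$, with $C$ independent of $Y$, once $h,\gamma,1/d$ are small in terms of $Y$.

Fix $Y$ with $C\sqrt Y\le\varepsilon Y$, and choose $k$ as above for $a=A_0\omega^2$. The linear map $A\mapsto\Gamma$ sends $[A_0,2A_0]$ onto a subinterval of $[Y,16Y]$ of length at least $Y$. Outside the preimage of $\mathcal E$ we have $\operatorname{spr}M>1$. Now (5.1) and Proposition 2.3 finish the proof. ∎

## 6. Instability at every large amplitude: proof of Theorem 1(c)

The next lemma says that growth within a period cannot be undone by the end of it. It is essential that the exponent $5$ does not depend on $Q$.

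**Lemma 6.1.** *For each $Q\ge1$ there are $h_0,d_1>0$ with the following property. Let $h\le h_0$ and $d\ge d_1$, and let $q\in C^1(\mathbb R;\mathbb R)$ satisfy $|q|,|\dot q|\le Q$. Then every solution of (3.2) on $[0,1]$ satisfies*
$$\sup_{0\le t\le1}\|z(t)\|\le e^{5/h}\big(\|z(0)\|+\|z(1)\|\big).$$

*Proof.* Normalize $\|z(0)\|+\|z(1)\|=1$, and put $E=e^{4/h}$. It suffices to prove $|\eta|_2\le E/h$, where the norm is taken over $(0,1)$. Indeed, Duhamel's formula and the first equation of (3.2) then give $\sup\|z\|\le CQh^{-3}E$, which is at most $e^{5/h}$ for small $h$.

Suppose instead that $|\eta|_2>E/h$. For $\alpha\in[3,4]$ put $\zeta=e^{\alpha t/h}\eta\,\mathbf 1_{[0,1]}$, so that
$$E\le h|\zeta|_2. \tag{6.1}$$
Let $\bar t(\alpha)\in[0,1]$ and $\mathsf v(\alpha)$ be the mean and variance of the probability density $|\zeta|^2/|\zeta|_2^2$. Differentiating in $\alpha$ gives
$$\bar t\,'(\alpha)=2\mathsf v(\alpha)/h. \tag{6.2}$$
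We will show that the right side exceeds $1$ throughout $[3,4]$, which is impossible. Constants below may depend on $Q$, but not on $h,d,\alpha$.

*Step 1: the equation for $\zeta$.* Use the unitary transform $\hat\zeta(\tau)=(2\pi h)^{-1/2}\int e^{-i\tau t/h}\zeta\,dt$. Let $\hat w$ be the transform of $e^{\alpha t/h}w\mathbf 1_{[0,1]}$, and let $s=-\alpha+i\tau$ with $\tau\ne0$. Then
$$s\hat\zeta-\langle\hat w,\mathbf e\rangle=R_1,\qquad(s+B)\hat w+\widehat{q\zeta}\,\mathbf e=R_2,$$
where the endpoint terms satisfy $|R_1|,\|R_2\|\le E$.

Let $\mathfrak n=\|(s+B)^{-1}\mathbf e\|$. The spectral theorem gives $|\tau|\mathfrak n^2=|\operatorname{Im}m(s)|\le|m(s)|\le1/|\tau|$. Also
$$\beta^{-1}=\langle(s+B)^{-1}\mathbf e,(\bar s+B)B^{-1}\mathbf e\rangle\le\mathfrak n(1+4|s|).$$
Eliminating $\hat w$, we obtain
$$D(s)\hat\zeta+\widehat{q\zeta}=R,\qquad|R|\le\frac{E(1+\mathfrak n)}{|\tau|\mathfrak n^2}\le CE\frac{(1+|\tau|)^2}{|\tau|},\qquad|D(s)|\ge\tau^2. \tag{6.3}$$

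*Step 2: high frequencies.* Let $\tau_1=2\sqrt Q$. Dividing (6.3) by $D(s)$ gives $\|\hat\zeta\|_{L^2(|\tau|>\tau_1)}\le\frac14|\zeta|_2+CE$. By (6.1), for small $h$,
$$\int_{|\tau|>\tau_1}|\hat\zeta|^2\le\tfrac14|\zeta|_2^2. \tag{6.4}$$

*Step 3: a commutator estimate.* Fix a real odd $\chi\in C_c^\infty(-2\tau_1,2\tau_1)$ with $\tau\chi(\tau)\ge0$ and $\chi(\tau)=\tau$ for $|\tau|\le\tau_1$. The multiplier $\chi$ is self-adjoint, and is convolution with $h^{-1}\check\chi(t/h)$ for a Schwartz function $\check\chi$. By Schur's test, its commutator with $q$ has norm at most $Ch$.

Multiply (6.3) by $\chi\overline{\hat\zeta}$, integrate, and take imaginary parts. Since $q$ is real, its term contributes only through this commutator. Using (6.1), we get
$$\int\tau\chi(\tau)\,\Theta(\tau)\,|\hat\zeta|^2\,d\tau\le C_1h|\zeta|_2^2,\qquad\Theta(\tau):=-\frac{\operatorname{Im}D(-\alpha+i\tau)}\tau. \tag{6.5}$$
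Take $C_1\ge1$, and fix $\delta=1/(64C_1)$.

By (3.3),
$$\Theta(\tau)=2\alpha\coth d-\beta+\sum_jc_j\kappa_j\Big(\frac{\kappa_j^2}{(\kappa_j-\alpha)^2+\tau^2}-1\Big).$$
So $\Theta$ is even and nonincreasing in $|\tau|$. For $\tau>0$,
$$-\operatorname{Im}D_\infty(-\alpha+i\tau)=2(\alpha-2)\tau+4\operatorname{Im}\sqrt{1-\alpha+i\tau}\ge4\sqrt2 .$$
By Lemma 3.1, for large $d$ we have $\Theta\ge1/|\tau|$ on $\delta\le|\tau|\le2\tau_1$, uniformly in $\alpha$. Monotonicity then gives
$$\Theta(\tau)\ge\frac1{\max(\delta,|\tau|)}\qquad(0<|\tau|\le2\tau_1).$$

Let $\tau_0=\sqrt{4C_1h\delta}$, which is at most $\delta$ for small $h$. Then $\tau^2\Theta\ge4C_1h$ on $\tau_0\le|\tau|\le\tau_1$. By (6.5), this range carries at most a quarter of $\int|\hat\zeta|^2$. With (6.4) we conclude that
$$\int_{|\tau|\le\tau_0}|\hat\zeta|^2\ge\tfrac12|\zeta|_2^2. \tag{6.6}$$

*Step 4: the uncertainty principle.* Cauchy–Schwarz with the weight $\mathsf v+(t-\bar t)^2$ gives Carlson's inequality $\|\zeta\|_{L^1}^2\le2\pi\sqrt{\mathsf v}\,|\zeta|_2^2$. Hence $\sup|\hat\zeta|^2\le h^{-1}\sqrt{\mathsf v}\,|\zeta|_2^2$. By (6.6), $\frac12\le2\tau_0h^{-1}\sqrt{\mathsf v}$, so
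$$\mathsf v\ge\frac{h^2}{16\tau_0^2}=\frac h{64C_1\delta}=h .$$
Then (6.2) gives $\bar t(4)-\bar t(3)\ge2$, a contradiction. ∎

*Proof of Theorem 1(c).* After a time translation, $\phi$ is even and $\phi\le-c_0<0$ on some interval $[0,t_1]$ with $0<t_1<1$. Put $\lambda=7/t_1$. By (3.3), $D(\lambda)$ is bounded uniformly in $d$. So we can fix $Y$ such that
$$q\le-\max(1,D(\lambda))\quad\text{on }[0,t_1]\qquad\text{whenever }\Gamma\ge Y. \tag{6.7}$$
Choose $k$ as in Section 5. Then $\Gamma\in[Y,8Y]$, so $|q|,|\dot q|\le Q$ for a fixed $Q$. If $a/(1+\omega^{3/2})$ is large, (5.1) shows that $h<t_1$ and that Lemma 6.1 applies.

*A Floquet solution of nonnegative type.* Let $\mathcal K$ be the completion of $\mathbb C\times H$ in the norm $(\beta|\ell_0(z)|^2+\|B^{-1/2}w\|^2)^{1/2}$. With $[\cdot,\cdot]$ it is a Pontryagin space with one positive square. In the coordinates $(\ell_0,w)$, system (3.2) reads
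$$h\dot\ell_0=-q\eta/\beta,\qquad h\dot w=-Bw-q\eta\,\mathbf e,\qquad\eta=\ell_0-\langle B^{-1}w,\mathbf e\rangle .$$
This is a bounded perturbation of $\operatorname{diag}(0,-B)$ on $\mathcal K$, so the evolution extends to $\mathcal K$. By parabolic smoothing, solutions lie in $L^2(0,1;\mathbb C\times H)$, and in $\mathbb C\times V$ for $t>0$. The integrated form of (3.6) extends by density.

Since $q$ is real and $q(1-t)=q(t)$, (3.5) shows that $[z(t),\tilde z(1-t)]$ is constant for any two solutions. Thus $[M_kz,\tilde z]=[z,M_k\tilde z]$.

Pontryagin's theorem [6, Chapter IX] states that a bounded self-adjoint operator on a Pontryagin space with one positive square has an eigenvector $z_0\ne0$ with $[z_0,z_0]\ge0$. Let $\rho$ be the corresponding eigenvalue of $M_k$. The solution $z(t)$ starting at $z_0$ satisfies $z(t+1)=\rho z(t)$.

*Its multiplier is large.* Write $N(t)=[z(t),z(t)]$. By (3.6) and (6.7),
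$$N(h)\ge\frac2h\int_0^h\|z\|^2dt>0 .$$
So there is $t_0\in(0,h)$ with $\|z(t_0)\|^2\le N(h)$. By (3.6), (3.7) and (6.7), $h\dot N\ge2\lambda N$ on $[h,t_1]$. Applying Lemma 6.1 on $[t_0,t_0+1]$, we find
$$e^{14/h-2\lambda}N(h)\le N(t_1)\le C\|z(t_1)\|^2\le Ce^{10/h}(1+|\rho|)^2N(h).$$
Hence $|\rho|\ge e^{1/h}$ for small $h$. In particular $z_0=\rho^{-1}z(1)\in\mathbb C\times V$, so $\rho$ is an eigenvalue of $M$.

The growth rate in the original time is $\omega\log|\rho|\ge\mu k^2\ge ca^{2/3}$. Proposition 2.3 gives nonlinear instability. ∎

## 7. Faraday waves: proof of Theorem 2

After a time translation, $f=\cos2\pi t$ and $\phi=-4\pi^2\cos2\pi t$. For a wavenumber $k$, let $K_k^+$ and $K_k^-$ be the operator
$$-(\mu^2k^3)^{-1}\big(\gamma+D(h\partial_t)\big)^{-1}\phi$$
acting on $1$-periodic and on $1$-antiperiodic $L^2$ functions, respectively. By (3.4) these real operators are trace class, and
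$$\|K_k^\pm\|\le C/(g+\sigma k^2). \tag{7.1}$$
The Fredholm determinants $\Delta_k^\pm(a)=\det(I-aK_k^\pm)$ are real entire functions equal to $1$ at $a=0$. The order of a zero $a_*$ is the algebraic multiplicity of the eigenvalue $1/a_*$.

### A subharmonic crossing at every wavenumber

**Proposition 7.1.** *For every $k$, the function $\Delta_k^-$ has a positive zero of odd order.*

*Proof.* It suffices to show that $\Delta_k^-(a)\le0$ for all large $a$, since a nonzero entire function cannot vanish on an interval. In this proof constants may depend on $k$ and $\omega$.

*Step 1: a continued fraction* (as in [8, 21]). Put
$$\epsilon=\frac1{2\pi^2\Gamma},\qquad\tau_n=\pi h(2n+1),\qquad Z_n=Z(\tau_n),\qquad W_n=-iZ_n .$$
By Lemma 3.1,
$$\operatorname{Re}W_n\ge c(1+n)^{3/2},\qquad|W_n|\le C(1+n)^2\qquad(n\ge0). \tag{7.2}$$
In the basis $e^{i\pi(2n+1)t}$, the matrix of $I-aK_k^-$ is tridiagonal. Its diagonal entries are $1$, and its $(n,n\pm1)$ entries are $-1/(\epsilon Z_n)$. Let $\Delta_N$ be the determinant of the block $-N-1\le n\le N$. Then $\Delta_N\to\Delta_k^-(a)$.

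Let $F_j$ be the determinant of the block $j\le n\le N$, with $F_{N+1}=1$, and put $R_j=\epsilon W_jF_j/F_{j+1}$. Expansion along the first row gives
$$R_N=\epsilon W_N,\qquad R_n=\epsilon W_n+\frac1{R_{n+1}}\quad(0\le n<N). \tag{7.3}$$
By downward induction $\operatorname{Re}R_n\ge\epsilon\operatorname{Re}W_n>0$, so no $F_n$ vanishes. Since $Z_{-1-n}=\overline{Z_n}$, splitting the matrix between $n=-1$ and $n=0$ gives
$$\Delta_N=|F_0|^2-\frac{|F_1|^2}{\epsilon^2|Z_0|^2}=|F_0|^2\big(1-|R_0|^{-2}\big).$$
So it is enough to prove $|R_0|<1$ for small $\epsilon$ and all large $N$.

*Step 2: a difference equation.* Let $\nabla\varphi_n=\varphi_{n+1}-\varphi_n$. For an integer $p\ge-1$, let $\mathcal S^p$ be the space of sequences $(\varphi_n)_{n\ge0}$ with $|\nabla^j\varphi_n|\le C_j(1+n)^{p-j}$ for all $j\geq 0$.

For $\varphi\in\mathcal S^p$, the equation $y_n+y_{n+1}=\varphi_n$ has exactly one solution in $\mathcal S^p$, and it depends continuously on $\varphi$. Uniqueness holds because $(-1)^n\notin\mathcal S^p$. The solution is
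$$y_n=\frac12\sum_{j=0}^{p+1}\big((-\nabla/2)^j\varphi\big)_n+\sum_{l\ge0}(-1)^l\big((-\nabla/2)^{p+2}\varphi\big)_{n+l}.$$

By Cauchy's estimates on the discs $|s-i\tau|\le\tau/2$, the sequences $\kappa s^2/(s+\kappa)$ at $s=i\tau_n$ are bounded in $\mathcal S^2$ uniformly in $\kappa>0$. So (3.3) converges in $\mathcal S^2$, and $W\in\mathcal S^2$. Let $y^{(1)}$ be the solution for $\varphi=W$. We compute $\operatorname{Re}y_0^{(1)}$ term by term from
$$\operatorname{Re}W_n=\beta\tau_n+\sum_jc_j\kappa_j\Big(\tau_n-\frac{\kappa_j^2\tau_n}{\tau_n^2+\kappa_j^2}\Big).$$
For $\varphi_n=\tau_n$ the solution is $y_n=\pi hn$, so $y_0=0$. For $\varphi_n=\tau_n/(\tau_n^2+\kappa^2)$ the solution lies in $\mathcal S^{-1}$ and so tends to zero. The partial fraction expansion of $\operatorname{sech}$ then gives
$$y_0=\sum_{n\ge0}(-1)^n\varphi_n=\frac1{4h}\operatorname{sech}\frac\kappa{2h}.$$
Not all $c_j$ vanish, by (7.2). Therefore
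$$\operatorname{Re}y_0^{(1)}=-\frac1{4h}\sum_jc_j\kappa_j^3\operatorname{sech}\frac{\kappa_j}{2h}<0. \tag{7.4}$$

*Step 3: an approximate solution of the recursion.* Substitute $\tilde R_n=1+\sum_{j=1}^{19}\epsilon^jy_n^{(j)}$ into (7.3). The equation at order $\epsilon$ is the one defining $y^{(1)}$. At order $\epsilon^j$ with $j\ge2$, it prescribes $y_n^{(j)}+y_{n+1}^{(j)}$ as a combination of products $y_{n+1}^{(j_1)}\cdots y_{n+1}^{(j_l)}$ with $l\ge2$ and $j_1+\dots+j_l=j$. Step 2 gives $y^{(j)}\in\mathcal S^{2j}$ by induction.

Let $n_1=\lfloor\epsilon^{-9/20}\rfloor$. For $n\le n_1$ we have $\epsilon(1+n)^2\le C\epsilon^{1/10}$, and hence
$$|\tilde R_n-1|\le C\epsilon^{1/10},\qquad\big|\tilde R_n-\epsilon W_n-1/\tilde R_{n+1}\big|\le C\big(\epsilon(1+n)^2\big)^{20}\le C\epsilon^2 .$$

*Step 4: comparison with the true solution.* On the right half-plane let
$$\mathsf d(R,R')=\frac{|R-R'|^2}{\operatorname{Re}R\,\operatorname{Re}R'} .$$
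This is an increasing function of the hyperbolic distance. Inversion preserves it, and translation by $\epsilon W_n$ decreases it. So the maps in (7.3) do not increase hyperbolic distance.

Let $R_n^*$, for $n\le n_1$, be the exact solution of the recursion with $R^*_{n_1}=\tilde R_{n_1}$. Hyperbolic and Euclidean distances are comparable near $1$. Summing the errors from Step 3 therefore gives
$$|R^*_n-\tilde R_n|\le Cn_1\epsilon^2=o(\epsilon)\qquad(0\le n\le n_1).$$
In particular $\operatorname{Re}(1/R^*_{n+1})\le2$ for $n<n_1$. For $N>n_1$ and $n<n_1$, the formula for $\mathsf d$ then gives
$$\mathsf d(R_n,R^*_n)\le\big(1+\tfrac12\epsilon\operatorname{Re}W_n\big)^{-1}\mathsf d(R_{n+1},R^*_{n+1}).$$
By (7.3), $\operatorname{Re}R_{n_1}\ge c\epsilon$ and $|R_{n_1}|\le C/\epsilon$. Using (7.2), we obtain
$$\mathsf d(R_0,R^*_0)\le C\epsilon^{-3}\exp\big(-c\epsilon n_1^{5/2}\big)\le C\epsilon^{-3}\exp\big(-c\epsilon^{-1/8}\big).$$
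Hence $R_0=1+\epsilon y_0^{(1)}+o(\epsilon)$, uniformly in $N>n_1$. By (7.4), $|R_0|<1$ for small $\epsilon$. ∎

### Bifurcation

The equations of Section 2 commute with horizontal translations and with the reflections in $x_1$ and $x_2$. Restrict them to flows invariant under both reflections and under a group of translations. Let $S$ be a translation that preserves this class and satisfies $S^2=I$ on it. We seek solutions on $[0,T]$ with
$$z(T)=Sz(0). \tag{7.5}$$
They extend to $2T$-periodic solutions by $U(t+T)=SU(t)$.

Section 4 gives $\operatorname{spr}M(0)<1$, so $S-M(0)$ is invertible. By Lemma 2.2, $\mathcal L_0$ with the condition (7.5) is an isomorphism onto the symmetric part of $\mathbb F$. The problem becomes
$$U=aKU+\mathcal L_0^{-1}\mathcal Q(U),\qquad KU=\mathcal L_0^{-1}(0,0,0,\phi(\omega t)\eta). \tag{7.6}$$

The operator $K$ factors through the compact map $U\mapsto\eta\in L^2_tH^{3/2}$. Reversing the two factors preserves nonzero eigenvalues and their algebraic multiplicities. On a cosine mode of wavenumber $k'$ on which $S=\pm1$, the reversed product is $K_{k'}^\pm$. Hence the algebraic multiplicity of $1/a_*$ for $K$ is the sum, over the cosine modes in the class, of the orders of vanishing of the corresponding $\Delta^\pm_{k'}$ at $a_*$.

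Suppose this sum is odd. We use Krasnosel'skii's argument [12]. Lyapunov–Schmidt reduction to the generalized eigenspace $\mathcal V$ turns (7.6) into a finite-dimensional real-analytic equation
$$(I-aK)y+O(|y|^2)=0,\qquad y\in\mathcal V .$$
The determinant of its linear part is $(1-a/a_*)^{\dim\mathcal V}$, which changes sign at $a_*$. By homotopy invariance of the Brouwer degree, nonzero solutions accumulate at $(0,a_*)$.

The curve selection lemma [17] says that a point in the closure of a semianalytic set is the endpoint of an analytic arc in that set. So there is an analytic curve $(U_\varepsilon,a_\varepsilon)$ of solutions starting at $(0,a_*)$, with $U_\varepsilon\ne0$ for $\varepsilon>0$. Write $U_\varepsilon=\varepsilon^nU_*+O(\varepsilon^{n+1})$ with $U_*\ne0$. Then $U_*=a_*KU_*$, so the surface component of $U_*$ is nonzero. It has mean zero, so it is nonconstant in space. Each of its nonzero Fourier coefficients solves $D(h\partial_t)\zeta+q\zeta=0$, so it is nonconstant in time.

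It remains to choose the class so that the sum is odd. Let $a_*$ be the zero of $\Delta_k^-$ given by Proposition 7.1.

*Proof of (a).* By (7.1), there is a largest integer $l\ge1$ such that $\Delta_{lk}^+$ or $\Delta_{lk}^-$ has a zero of odd order at $a_*$. Use flows independent of $x_2$ and $2\pi/(lk)$-periodic in $x_1$. If $\Delta^-_{lk}$ has odd order, let $S$ be translation by $\pi/(lk)$ in $x_1$. Otherwise let $S=I$. The mode $\cos lkx_1$ contributes an odd number to the sum. Every higher mode contributes an even number, by maximality of $l$.

*Proof of (b).* We claim that for almost every $(g,\sigma)$, the functions $\Delta_k^-$ and $\Delta_{k'}^\pm$ have no common positive zero for any distinct lattice wavenumbers $k,k'$.

There are countably many pairs, so fix one. The quantities $G=g+\sigma k^2$ and $G'=g+\sigma k'^2$ are linear coordinates on the $(g,\sigma)$-plane. The first determinant depends on $(g,\sigma)$ only through $G$, and the second only through $G'$. For fixed $G$, the first has countably many zeros $a$. For each such $a$, the second is real-analytic in $G'>0$. It is nonzero for large $G'$, because
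$$\inf_\tau|Z(\tau)|\ge\inf_\tau\max\big(|\tau|/4,\ \gamma-C\tau^2\big)\to\infty\qquad\text{as }\gamma\to\infty .$$
So it vanishes for only countably many $G'$. The exceptional set of $(G,G')$ is a countable union of compact sets, and Fubini's theorem proves the claim.

For such $(g,\sigma)$, the construction in (a) has $l=1$ and uses the half-wavelength translation. Only the mode $\cos kx_1$ contributes to the kernel, and its coefficient is antiperiodic. This gives the stated expansion.

For the three-dimensional patterns take $k=(\xi_1^2+\xi_2^2)^{1/2}$. Use flows invariant under the translations $(\pi/\xi_1,\pm\pi/\xi_2)$, and let $S$ be translation by $(\pi/\xi_1,0)$. The modes are $\cos j_1\xi_1x_1\cos j_2\xi_2x_2$ with $j_1\equiv j_2\pmod 2$, and $S$ acts on them by $(-1)^{j_1}$. The condition on $\xi_1/\xi_2$ gives $2\xi_1>k$ and $2\xi_2>k$, so only the mode $j_1=j_2=1$ has wavenumber $k$. By the claim, it is the only mode that contributes at $a_*$, and its contribution is odd. ∎
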